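\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{assumption}[Theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\e{\epsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Invariant measures and anomalous dissipation for the undamped stochastic Camassa--Holm equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the dissipative solutions of the periodic Camassa--Holm equation with additive noise have an invariant measure, although the equation has neither viscosity nor damping. The stationary states of the viscous equation have bounded mean energy as the viscosity vanishes, and subsequences converge in law in $H^1$ to such a measure. Under every limit, the slope has a cubic tail with an explicit constant.
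\end{abstract}

\noindent{\em Mathematics Subject Classification:\/} 60H15, 37L40, 35Q35

\noindent{\em Keywords:\/} Invariant measures, Camassa--Holm equation, wave breaking, anomalous dissipation, inviscid limit, tightness

\section{Introduction}

We study the large time statistics of the randomly forced Camassa--Holm equation
\begin{equation}\label{CH}
du+(uu_x+P_x)\,dt=dW,\qquad P-P_{xx}=u^2+\tfrac12u_x^2,
\end{equation}
on a circle. The nonlinearity formally conserves the energy $\frac12\int(u^2+u_x^2)\,dx$, while the noise supplies energy at a constant mean rate $\eta>0$. We prove that the breaking of waves is enough to balance this input: the Markov semigroup of dissipative solutions has an invariant measure. We obtain it as a limit of stationary states of
\begin{equation}\label{CHnu}
du+(uu_x+P_x)\,dt=\nu u_{xx}\,dt+dW .
\end{equation}
These states dissipate energy at the rate $\eta$, and we show that their mean energy stays bounded as $\nu\to0$. This property is called anomalous dissipation, or the zeroth law of turbulence. In the limit, the slope obeys the exact law
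\begin{equation}\label{tail}
\lim_{K\to\infty}K^3\,\E\,\bigl|\{x:u_x(x)<-K\}\bigr|=\tfrac43\,\eta .
\end{equation}

Stationary states sustained by singularities alone are known for scalar conservation laws. E, Khanin, Mazel, and Sinai constructed the invariant measure of the inviscid Burgers equation in \cite{EKMS}. More general fluxes were treated by Debussche and Vovelle \cite{DV}, and bounds uniform in the viscosity were obtained by Boritchev \cite{Bo}. In these problems the nonlinearity itself gives compactness in the energy space.

The Camassa--Holm equation \cite{CH} models shallow water waves. Its solutions stay continuous, but their slope may tend to $-\infty$ in finite time \cite{CE}. Xin and Zhang \cite{XZ} continued them past this time by vanishing viscosity. Bressan and Constantin \cite{BC} and Holden and Raynaud \cite{HR} constructed dissipative solutions in Lagrangian variables, and Jamr\'oz \cite{J} proved uniqueness. For stochastic versions of the equation, see \cite{CGG} for strong solutions, \cite{CrH} for wave breaking, and \cite{GHKP} for global dissipative martingale solutions with transport noise. These works concern the Cauchy problem. To our knowledge, no invariant measure has been constructed in a regime in which waves keep breaking.

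There are two obstacles. The equation has no term that visibly absorbs energy, and peakons travel without any loss. Also, the flow does not regularize in $H^1$. Since $P$ is quadratic in $u_x$, a weak limit of solutions need not be a solution. The method of \cite{XZ} propagates strong compactness from the initial data, and for stationary solutions this compactness is exactly what has to be proved.

For the first obstacle, we use an entropy supported in the region $u_x<-|u|$. This region appears in the blowup criterion of Brandolese \cite{Br}; see \cite{BrC} for the periodic case. The production of this entropy is superquadratic, while its viscous dissipation is at most a multiple of $\eta$. For the second, we follow the defect $\sigma$ in the weak limit of $u_x^2$. We show that $\sqrt\sigma$ is transported as a density whose mass cannot grow, much like the density in the two-component system \cite{CI}, and that this mass is lost on characteristics that break. The noise breaks almost every characteristic, so a stationary defect must vanish. The mean energies therefore converge, which turns weak convergence into strong convergence. This last step is the principle behind Ball's energy method \cite{B}, which was applied to the laws of stochastic equations by Ekren, Kukavica, and Ziane \cite{EKZ}. We do not address the uniqueness of the invariant measure.

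Section~\ref{sec2} fixes the notation, and Section~\ref{sec3} states the results and reduces the main theorem to a tightness lemma. Section~\ref{sec4} contains the deterministic estimate of the defect, together with the well-posedness of \eqref{CH}. The lemma is proved in Section~\ref{sec5}. In Section~\ref{sec6} we derive \eqref{tail} and a universal decay rate for the unforced equation.

\section{Notations}\label{sec2}

Fix $L>0$ and $\kappa\in\R$, and let $\T=\R/L\mathbb Z$. Functions on $\T$ are identified with periodic functions, and integrals without limits are taken over $\T$. We write $q=u_x$ and
\[
\|u\|^2=\int(u^2+q^2),\qquad s_\pm=\max(\pm s,0),\qquad \langle s\rangle=(1+s^2)^{1/2}.
\]
Let $H_\kappa$ be the set of $u\in H^1(\T)$ with mean value $\kappa$, and let $\cX$ be its Borel subset on which $\esssup q<\infty$.

The pressure is $P=\cK(u^2+q^2/2)$, where $\cK f(x)=\frac12\int_\R e^{-|x-y|}f(y)\,dy$. If $0\le f\in L^1(\T)$, then $\cK f\in C^1$ and
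\begin{equation}\label{K}
|(\cK f)_x|\le\cK f\le C\|f\|_{L^1}.
\end{equation}
We need two further inequalities for $u\in H_\kappa$. The first is
\begin{equation}\label{press}
P+\theta P_x\ge\tfrac12u^2+c_0\|u\|^2,\qquad |\theta|\le1,\qquad c_0=\frac1{2(e^L-1)} .
\end{equation}
Indeed, $F_\pm=P\pm P_x-u^2/2$ satisfies $(1\mp\partial_x)F_\pm=\frac12(u\pm q)^2$. Hence $F_\pm(x)=\frac12\int_0^\infty e^{-y}(u\pm q)^2(x\pm y)\,dy$, and $\int(u\pm q)^2=\|u\|^2$. The second is
\begin{equation}\label{BV}
\|q\|_{L^1}\le C\Bigl(|\kappa|+\int(q+|u|)_-\Bigr).
\end{equation}
To prove it, put $d=(q+|u|)_-$. Replacing $u(x)$ by $-u(-x)$ if necessary, we may assume that $\|u\|_{L^\infty}=u(x_0)$. Let $x_1\in[x_0,x_0+L]$ be the first point where $u\le|\kappa|$. On $[x_0,x_1]$ we have $(e^xu)'\ge-e^xd$, so $\|u\|_{L^\infty}\le e^L(|\kappa|+\int d)$. It remains to note that $\|q\|_{L^1}=2\int q_-\le2\int(d+|u|)$.

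\section{The Camassa--Holm equation}\label{sec3}

Let $W(t,x)=\sum_jg_j(x)\beta_j(t)$, where the $\beta_j$ are independent Brownian motions, and set
\[
\Gamma_0=\sum_jg_j^2,\qquad\Gamma_1=\sum_j(g_j')^2,\qquad\eta=\frac12\int(\Gamma_0+\Gamma_1).
\]

\begin{assumption}\label{A}
i) Each $g_j$ has mean zero, and $\sum_j\|g_j\|_{H^4}^2<\infty$.\\
ii) $\sum_j(g_j'(x)+\theta g_j(x))^2>0$ for all $x\in\T$ and $\theta\in[-1,1]$.
\end{assumption}

The second condition holds as soon as the sine and the cosine of one frequency are forced. In particular, it holds for every nonzero spatially homogeneous noise.

The viscous problem is semilinear and its theory is standard. The map $N(u)=uu_x+P_x$ is bounded and quadratic from $H^1$ to $L^2$, and
\begin{equation}\label{cancel}
\int N(u)(u-u_{xx})=0,\qquad u\in H^2 .
\end{equation}
Let $\nu>0$, $u_0\in H_\kappa$, and let $W\in C([0,\infty);H^4)$ have mean zero. The contraction principle, applied to $u-W$, gives a unique solution of \eqref{CHnu} in $C_tH^1\cap L^2_tH^2$, which depends continuously on $(u_0,W)$. It is global by the energy estimate in Lemma~\ref{visc}. For the Wiener process above, It\^o's formula reads
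\[
d\|u\|^2+2\nu\|u_x\|^2dt=2\eta\,dt+2(u,dW)_{H^1}.
\]
The Krylov--Bogolyubov argument then gives an invariant measure on $H_\kappa$. Throughout, $\mu_\nu$ denotes an arbitrary such measure. By Poincar\'e's inequality and It\^o's formula for the powers of $\|u\|^2$, all moments of $\|u\|$ under $\mu_\nu$ are finite, and
\begin{equation}\label{balance}
\nu\int_{H_\kappa}\|u_x\|^2\,\mu_\nu(du)=\eta .
\end{equation}

\begin{definition}
Let $W\in C([0,T];H^4)$ have mean zero. A function $u\in C([0,T]\times\T)\cap L^\infty(0,T;H^1)$ is a \emph{dissipative solution} of \eqref{CH} if $u_x$ is essentially bounded above and $\partial_t(u-W)+uu_x+P_x=0$ in distributions.
\end{definition}

\begin{Theorem}\label{wp}
For every $u_0\in\cX$ and every $W\in C([0,\infty);H^4)$ with mean zero, there is a unique $u$ with $u(0)=u_0$ that is a dissipative solution on each $[0,T]$. It is the locally uniform limit, as $\nu\to0$, of the solutions of \eqref{CHnu} with the same data.
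\end{Theorem}

For $W=0$, results of this kind are in \cite{XZ,BC,J}. The theorem is proved at the end of Section~\ref{sec4}.

\subsection{The semigroup}

We have $u(t)\in\cX$ for all $t$. As a pointwise limit of continuous maps, $u(t)$ is a Borel function of $u_0$ and $W|_{[0,t]}$ with values in $C(\T)$, and hence also with values in $H^1$. By uniqueness and the independence of the increments of $W$, the kernels
\[
\cP_t(u_0,B)=\PP(u(t)\in B)
\]
form a Markov semigroup on $\cX$. A probability measure $\mu$ on $\cX$ is \emph{invariant} if $\mu\cP_t=\mu$ for all $t\ge0$.

\subsection{Main results}

\begin{Theorem}\label{main}
Let Assumptions~\ref{A} hold. For every $\kappa\in\R$, the semigroup $\cP_t$ has an invariant measure. More precisely:\\
a) For every $p\in[2,3)$,
\[
\sup_{\nu>0}\int_{H_\kappa}\|u\|_{W^{1,p}}^p\,\mu_\nu(du)<\infty .
\]
b) If $\nu_n\to0$, then a subsequence of $\mu_{\nu_n}$ converges weakly as measures on $H^1(\T)$ with its norm topology. Every such limit is carried by $\cX$ and is invariant for $\cP_t$.
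\end{Theorem}

Part (a) with $p=2$, together with \eqref{balance}, is the zeroth law. The next theorem shows that the range of $p$ cannot be enlarged.

\begin{Theorem}\label{T.tail}
If the law of $u$ is one of the limits in Theorem~\ref{main}(b), then \eqref{tail} holds.
\end{Theorem}

Theorem~\ref{main} rests on the following statement.

\begin{Lemma}\label{tight}
Let Assumptions~\ref{A} hold.\\
i) If $p\in(2,3)$ and $u$ has law $\mu_\nu$, then
\[
\E\|q\|_{L^p}^p+\E\bigl[\|u\|^2(1+\|q\|_{L^1})\bigr]\le C_p,
\]
with $C_p$ independent of $\nu$ and $\mu_\nu$.\\
ii) Let $\nu_n\to0$. Along a subsequence, one can realize on one probability space stationary solutions $(u^n,W^n)$ of \eqref{CHnu} with marginals $\mu_{\nu_n}$, and a pair $(u,W)$, with the following properties. Almost surely, $u^n\to u$ locally uniformly, $W^n\to W$ in $C([0,T];H^4)$ for all $T$, and $u$ is a dissipative solution driven by $W$. Moreover, $\E\|u^n(0)-u(0)\|^2\to0$.
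\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (a) follows from Lemma~\ref{tight}(i) and Poincar\'e's inequality. In the setting of Lemma~\ref{tight}(ii), the measures $\mu_{\nu_n}$ converge on $H^1$ to the law $\mu$ of $u(0)$, and $\mu(\cX)=1$. Since $u^n(0)$ is independent of $W^n$, the limit $u(0)$ is independent of the Wiener process $W$. By Theorem~\ref{wp}, the law of $u(t)$ is therefore $\mu\cP_t$. This law is also $\mu$, because $u$ is a limit of stationary processes. The argument applies to every convergent sequence $\mu_{\nu_n}$, which proves (b).
\end{proof}

\section{A pathwise compactness result}\label{sec4}

This section is deterministic. We remove the force by setting
\[
v=u-W,\qquad w=W_x,\qquad r=v_x=q-w .
\]
For a solution of \eqref{CHnu},
\begin{equation}\label{r}
r_t+ur_x=-\tfrac12r^2-wr+G+\nu r_{xx},\qquad G=u^2-P-\tfrac12w^2-uw_x+\nu w_{xx}.
\end{equation}
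Consequently, if $S'$ is Lipschitz, then
\begin{equation}\label{ren}
S(r)_t+(uS(r))_x=(r+w)S(r)+S'(r)\bigl(G-\tfrac12r^2-wr\bigr)+\nu S(r)_{xx}-\nu S''(r)r_x^2 .
\end{equation}
We begin with the forced version of the estimates of \cite{XZ}.

\begin{Lemma}\label{visc}
Let $u$ solve \eqref{CHnu} with $0<\nu\le1$, $\|u(0)\|\le R$, and $\|W\|_{C([0,T];H^4)}\le R$. Then, with $C=C(R,T)$,
\[
\sup_{t\le T}\|u\|^2+\int_0^T\Bigl(\nu\|u_x\|^2+\|v_t\|_{L^2}^2+\int|q|^{5/2}\Bigr)dt\le C,\qquad q\le C\Bigl(1+\frac1t\Bigr).
\]
If also $q(0)\le R$, then $q\le C$ on $[0,T]\times\T$.
\end{Lemma}

\begin{proof}
By \eqref{cancel}, $\int N(u)(v-v_{xx})=-\int N(u)(W-W_{xx})$. Thus $\frac d{dt}\|v\|^2+2\nu\|v_x\|^2\le C(1+\|v\|^2)$. This bounds the first two terms, and the equation then bounds $v_t$. In particular, $G$ is bounded. The $L^{5/2}$ bound follows by integrating \eqref{ren} with $S(r)=r\langle r\rangle^{1/2}$, for which $S''$ is bounded and $rS-r^2S'/2\ge|r|^{5/2}/4$. Finally, $-r^2/2-wr+G\le-r^2/4+C$. Hence $4/t+C'$ and $C'$ are supersolutions of \eqref{r} for large $C'$, and the maximum principle gives the one-sided bounds.
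\end{proof}

Limits of viscous solutions may carry a defect. We call $(u,\sigma)$ a \emph{generalized solution} if $u\in C([0,T]\times\T)\cap L^\infty_tH^1$, $q\le M$ for some $M\ge0$, $0\le\sigma\in L^\infty_tL^1$, and
\[
v_t+uq+\bar P_x=0,\qquad\bar P=P+\tfrac12\cK\sigma .
\]
By \eqref{K}, the inequality \eqref{press} remains true for $\bar P$. For such a solution we put
\[
e=r^2+\sigma,\qquad G=u^2-\bar P-\tfrac12w^2-uw_x .
\]
The function $G$ is bounded and $\frac12$-H\"older in $x$, uniformly in $t$.

Since $q\le M$, the problem $Y_t=u(t,Y)$, $Y(0,\alpha)=\alpha$, has a unique forward solution, which is nondecreasing and Lipschitz in $\alpha$. For an interval $I$ of length at most $L$, let $I_t=Y(t,I)$ and
\[
\ell(t)=|I_t|,\qquad Q(t)=\int_{I_t}r,\qquad\cE(t)=\int_{I_t}e .
\]
Note that $\ell(t)\le\exp(M(t-s))\,\ell(s)$ for $s\le t$. The proof of the next lemma follows Dafermos \cite{D}.

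\begin{Lemma}\label{char}
Let $(u,\sigma)$ be a generalized solution.\\
i) Along every characteristic, $v(t,Y)$ is Lipschitz in $t$, with derivative $-(\bar P_x+uw)(t,Y)$. Moreover,
\begin{equation}\label{lQ}
\ell'=Q+\int_{I_t}w,\qquad Q'=\tfrac12\cE+\int_{I_t}G .
\end{equation}
ii) Let $f\ge0$ and $h$ be integrable, and suppose that $f_t+(uf)_x\le h$ weakly on $[0,T)\times\T$, with initial datum $f_0\in L^1$. If $0\le\theta\in C^1([0,T])$, then for almost every $t$,
\[
\theta(t)\int_{I_t}f\le\theta(0)\int_If_0+\int_0^t\int_{I_s}(\theta'f+\theta h)\,dx\,ds .
\]
\end{Lemma}

\begin{proof}
With $U=u(t,Y)$, we have
\[
\frac d{dt}\,\frac1\e\int_Y^{Y+\e}v=\frac1\e\int_Y^{Y+\e}\bigl((U-u)r-uw-\bar P_x\bigr).
\]
The first term on the right is at most $\|q\|_{L^2(Y,Y+\e)}\|r\|_{L^2}$ in absolute value, so it tends to zero boundedly. This proves the first claim. The formula for $Q'$ follows by taking the difference at the endpoints of $I_t$, since $-(\bar P_x+uw)_x=e/2+G$. The formula for $\ell'$ is immediate.

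For (ii), let $\phi_\e=\min(1,\operatorname{dist}(x,\R\setminus I_t)/\e)$. The bound $q\le M$ gives
\[
\partial_t\phi_\e+u\,\partial_x\phi_\e\le M\mathbf 1_{\{0<\phi_\e<1\}} .
\]
We test the inequality with $\theta\phi_\e$ times a cutoff in time, use $f\ge0$, and let $\e\to0$.
\end{proof}

Given $\alpha\in\T$ and $c_*\in\R$, consider the Riccati equation
\begin{equation}\label{ric}
c'=-\tfrac12c^2-w(t,Y(t,\alpha))\,c+G(t,Y(t,\alpha)),\qquad c(0)=c_* .
\end{equation}
Its solution is bounded above. Let $\tau(\alpha)$ be the time at which it reaches $-\infty$, with $\tau(\alpha)=\infty$ if there is no such time. If $\tau$ is finite, then $(1/c)'\to1/2$ as $t\uparrow\tau$, and hence
\begin{equation}\label{intc}
\int_0^\tau c\,dt=-\infty .
\end{equation}

\begin{Theorem}\label{defect}
Let $\nu_n\to0$ and $W^n\to W$ in $C([0,T];H^4)$. Let $u^n$ be corresponding solutions of \eqref{CHnu}, with $\sup_n\|u^n(0)\|<\infty$ and $r^n(0)\le c_*$. Suppose that $u^n\to u$ uniformly and that, in the sense of measures,
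\[
(q^n)^2\rightharpoonup q^2+\sigma,\qquad q^n(0)^2\rightharpoonup q(0)^2+\sigma_0,\qquad\text{with }\sigma_0\in L^1(\T).
\]
Then $(u,\sigma)$ is a generalized solution, and for almost every $t\in(0,T)$,
\begin{equation}\label{def}
\int\sqrt{\sigma(t,x)}\,dx\le\int_{\{\tau>t\}}\sqrt{\sigma_0(\alpha)}\,d\alpha .
\end{equation}
\end{Theorem}

\begin{proof}
By Lemma~\ref{visc}, the functions $q^n$ are uniformly bounded above, and $(q^n)^2$ is bounded in $L^{5/4}_{t,x}\cap L^\infty_tL^1$. The first assertion follows by passing to the limit in the equation. Next, \eqref{ren} with $S=r^2$ gives in the limit
\begin{equation}\label{e}
e_t+(ue)_x\le-we+2Gr,
\end{equation}
with initial datum $e_0=r(0)^2+\sigma_0$. The only product of two weakly convergent factors in this passage is $P^nr^n$. It equals $(P^nv^n)_x-P^n_xv^n$, and so it converges to $\bar Pr$.

\emph{Step 1: An almost monotone determinant.}
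For an interval $I$, set $\Delta_I=\ell\cE-Q^2$, where $\cE(0)=\int_Ie_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Dbounds}
\Bigl(\int_{I_t}\sqrt\sigma\Bigr)^2\le\ell\int_{I_t}\sigma\le\Delta_I(t)\le\ell\cE .
\end{equation}
Apply Lemma~\ref{char}(ii) to \eqref{e} with $\theta=\ell$, and use \eqref{lQ}. The terms $Q\cE$ cancel. For almost every $t$ we obtain
\[
\Delta_I(t)\le\Delta_I(0)+\int_0^t\ell\int_{I_s}\bigl(2(G-G_{I_s})r-(w-w_{I_s})e\bigr)\,dx\,ds,
\]
where the subscript $I_s$ denotes the average over $I_s$. The H\"older bounds on $G$ and $w$ then give
\begin{equation}\label{Dmono}
\Delta_I(t)\le\Delta_I(0)+C|I|^{3/2}\int_0^T\int_{I_s}(1+e)\,dx\,ds .
\end{equation}

\emph{Step 2: Collapse.}
We claim that if $\tau(\alpha)\le t$, then
\begin{equation}\label{collapse}
|I_t|/|I|\to0\qquad\text{as }|I|\to0,\ \alpha\in I .
\end{equation}
Write $Y=Y(\cdot,\alpha)$ and fix $t'<\tau(\alpha)$. The functions $G^n$ converge weakly-$*$ to $G$ and are equicontinuous in $x$. Therefore
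\[
c_n(s)=c(s)+\int_0^s(G^n-G)(s',Y(s'))\,ds'
\]
converges to $c$ uniformly on $[0,t']$. The functions $f^n=(r^n-c_n)_+$ are uniformly bounded on $[0,t']\times\T$ and vanish initially. By \eqref{r} and convexity,
\begin{align*}
f^n_t+(u^nf^n)_x-\nu_nf^n_{xx}
&\le\mathbf 1_{\{r^n>c_n\}}\bigl(\tfrac12(f^n)^2-\tfrac12c_n^2-c_nw^n+G^n-c_n'\bigr)\\
&\le Cf^n+C\operatorname{dist}(x,Y)^{1/2}+o(1),
\end{align*}
where the distance is taken on $\T$ and $C$ may depend on $t'$. Let $f$ be a weak-$*$ limit point of $f^n$. Then $f\ge0$ and $f\ge r-c$. Lemma~\ref{char}(ii) and Gronwall's inequality give $\int_{I_s}f\le C|I|^{3/2}$ for almost every $s\le t'$. By \eqref{lQ},
\[
\ell'\le(c+\|w\|_{L^\infty})\,\ell+C|I|^{3/2}\qquad\text{on }[0,t'].
\]
It follows that
\[
\limsup_{|I|\to0}\frac{|I_t|}{|I|}\le\exp\Bigl((M+\|w\|_{L^\infty})T+\int_0^{t'}c\,ds\Bigr).
\]
Letting $t'\uparrow\tau(\alpha)$ and using \eqref{intc}, we obtain \eqref{collapse}.

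\emph{Step 3: Summation.}
Fix $t$ such that $e(t)\in L^1$ and \eqref{Dmono} holds for all dyadic intervals. Partition $\T$ into dyadic intervals of length $\delta$. For $\e>0$, let $A_\delta$ be the union of those with $|I_t|>\e|I|$. We use \eqref{Dmono} on these intervals and the upper bound in \eqref{Dbounds} on the others. By the Cauchy--Schwarz inequality,
\[
\int\sqrt{\sigma(t)}\le\sum_I\sqrt{\Delta_I(t)}\le\sum_{I\subset A_\delta}\sqrt{\Delta_I(0)}+C\delta^{1/4}+\Bigl(\e L\int e(t)\Bigr)^{1/2}.
\]
The step function equal to $\Delta_I(0)/|I|^2=(e_0)_I-(r(0)_I)^2$ on each $I$ converges to $\sigma_0$ in $L^1$ as $\delta\to0$. Hence its square root converges to $\sqrt{\sigma_0}$ in $L^2$. By Step~2, a point with $\tau(\alpha)\le t$ lies outside $A_\delta$ for all small $\delta$. Letting $\delta\to0$ and then $\e\to0$ proves \eqref{def}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wp}]
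By Lemma~\ref{visc}, any sequence of viscous solutions with data $(u_0,W)$ and $\nu_n\to0$ has a subsequence to which Theorem~\ref{defect} applies with $\sigma_0=0$. Thus $\sigma=0$, and the limit is a dissipative solution. It remains to prove uniqueness, for which we adapt the Lagrangian method of \cite{BC,HR}.

Let $u$ be a dissipative solution. Integrate \eqref{lQ} in time, change variables by $x=Y(s,\alpha)$, and differentiate with respect to an endpoint of $I$. For almost every $\alpha$, the functions $J=Y_\alpha$ and $Z=r(t,Y)J$ then have absolutely continuous versions satisfying
\[
J'=Z+wJ,\qquad Z'=\tfrac12r^2J+GJ,\qquad J(0)=1,\quad Z(0)=r(0,\alpha).
\]
Since $J'\le MJ$, the function $J$ stays zero after its first zero $t^*(\alpha)$. For $t<t^*$, write $(\sqrt J,Z/\sqrt J)=\rho(\cos\vartheta,\sin\vartheta)$ with $|\vartheta|<\pi/2$. Then
\begin{align*}
\vartheta'&=G\cos^2\vartheta-w\sin\vartheta\cos\vartheta-\tfrac12\sin^2\vartheta,\\
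(\log\rho)'&=\tfrac12w\cos2\vartheta+(G+\tfrac12)\sin\vartheta\cos\vartheta .
\end{align*}
We continue $\vartheta$ and $\rho$ to $[0,T]$ by these equations. Then $\rho\le C\langle r(0,\alpha)\rangle$. Also, there is $\e_0>0$ such that $\vartheta'\le-1/4$ whenever $\vartheta$ is within $\e_0$ of $\pm\pi/2$. In particular, $t^*$ is the first time at which $\vartheta=-\pi/2$. With $U=u(t,Y)$,
\begin{gather*}
P(t,Y(t,\alpha))=\frac12\int_\R e^{-|Y(t,\alpha)-Y(t,\alpha')|}\,h(t,\alpha')\,d\alpha',\\
h=\rho^2\bigl(U^2\cos^2\vartheta+\tfrac12(\sin\vartheta+w\cos\vartheta)^2\bigr)\mathbf 1_{\{t<t^*\}} .
\end{gather*}
The same formula with the additional factor $\operatorname{sgn}(\alpha'-\alpha)$ gives $P_x(t,Y(t,\alpha))$.

Now take two solutions with the same data. Let $D(t)$ be the essential supremum, over $\alpha$ and over times up to $t$, of the differences of their values of $Y$, $U$, $\vartheta$, and $\log\rho$. The transversality of $\vartheta$ at $-\pi/2$ gives $|t_1^*\wedge t-t_2^*\wedge t|\le CD(t)$. The above equations, the equation $Y_t=U$, and Lemma~\ref{char}(i) now yield
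\[
D(t)\le C\int_0^tD\,ds+CD(t)\int_{\{\alpha\in\T:\ t_1^*\wedge t_2^*\le t\}}\langle r(0,\alpha)\rangle^2\,d\alpha .
\]
The last integral tends to zero with $t$. Thus $D=0$ for a short time, and the two solutions coincide there. Restarting from the last time up to which they agree proves uniqueness on $[0,T]$.
\end{proof}

\section{Proofs of tightness for the Camassa--Holm equation}\label{sec5}

We first record two consequences of It\^o's formula for solutions of \eqref{CHnu}. The slope satisfies
\[
dq+uq_x\,dt=\bigl(-\tfrac12q^2+u^2-P+\nu q_{xx}\bigr)dt+dW_x .
\]
Hence, if $S\in C^2$ and $S''$ is bounded, the drift of $\int S(q)$ equals
\begin{equation}\label{itoS}
\int\Bigl(qS-\tfrac12q^2S'+(u^2-P)S'+\bigl(\tfrac12\Gamma_1-\nu q_x^2\bigr)S''\Bigr).
\end{equation}

\begin{Lemma}\label{entropy}
Let $\lambda>0$ satisfy $\lambda^3\ge\sup\Gamma_0$, and set $\varphi(u)=(\lambda^2+u^2)^{1/2}$ and $y=(q+\varphi(u))_-$. Then the drift of $\int y^2$ is at least
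\[
2c_0\|u\|^2\int y-4\nu\|u_x\|^2 .
\]
\end{Lemma}

\begin{proof}
The function $z=q+\varphi(u)$ satisfies
\begin{align*}
dz+uz_x\,dt={}&\bigl(\nu z_{xx}-\nu\varphi''q^2-\tfrac12q^2+u^2-P-\varphi'P_x+\tfrac12\varphi''\Gamma_0\bigr)dt\\
&+\sum_j(g_j'+\varphi'g_j)\,d\beta_j .
\end{align*}
Apply It\^o's formula to $\int z_-^2$, through smooth convex approximations. The It\^o correction and the contribution of $\nu\varphi''q^2$ are nonnegative. The drift is therefore at least
\[
\int\Bigl(qy^2+q^2y+y\bigl(2(P+\varphi'P_x-u^2)-\varphi''\Gamma_0\bigr)\Bigr)-2\nu\int z_x^2 .
\]
Where $y>0$, we have $q=-y-\varphi$, so $qy^2+q^2y=\varphi y(y+\varphi)\ge(\lambda^2+u^2)y$. Since $|\varphi'|\le1$ and $\varphi''\le1/\lambda$, it follows from \eqref{press} that the first integrand is at least
\[
y\bigl(\lambda^2-\Gamma_0/\lambda+2c_0\|u\|^2\bigr)\ge2c_0\|u\|^2y .
\]
Finally, $\int z_x^2\le2\|u_x\|^2$.
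\end{proof}

The next lemma says that every characteristic breaks almost surely. It is the only place where Assumption~\ref{A}(ii) is used.

\begin{Lemma}\label{explode}
Let $W$ be a Wiener process as in Assumptions~\ref{A} with respect to a filtration $\cF_t$. Let $(u,\sigma)$ be an adapted generalized solution on every $[0,T]$, and suppose that $u$ is stationary. For any fixed $\alpha$ and $c_*$, the explosion time of \eqref{ric} is almost surely finite.
\end{Lemma}

\begin{proof}
The characteristic $Y=Y(\cdot,\alpha)$ is adapted and continuously differentiable. Put $U=u(t,Y)$ and $\xi=c+w(t,Y)$. By Lemma~\ref{char}(i) and \eqref{ric}, for $t<\tau$,
\[
dU=-\bar P_x\,dt+\sum_jg_j(Y)\,d\beta_j,\qquad
d\xi=\bigl(-\tfrac12\xi^2+U^2-\bar P\bigr)dt+\sum_jg_j'(Y)\,d\beta_j .
\]
Let $z=\xi+\langle U\rangle$. By Assumptions~\ref{A} and compactness, the density of its quadratic variation lies in a fixed interval $[\gamma_1,\gamma_2]\subset(0,\infty)$. By \eqref{press} and the Sobolev inequality, its drift is at most
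\[
-\tfrac12z^2+z\langle U\rangle-c_1\langle U\rangle^2+C\le B(z):=-\tfrac12z^2+\frac{z_+^2}{4c_1}+C,
\]
with deterministic constants $c_1,C>0$.

Fix $R>0$, and choose $A\ge2$ such that $B(z)+\gamma_2\le-z^2/4$ for $z\le-A$. Choose a continuous function $h\le1$ that equals $2/|z|$ for $z\le-A-1$ and equals a negative constant on $[-A,R+1]$. We take the constant so that $B+\gamma_1h/2\le-1$ on that interval. Define $\psi$ on $(-\infty,R+1]$ by
\[
\psi'(z)=\exp\int_0^zh,\qquad\psi(-\infty)=0 .
\]
Near $-\infty$, the derivative $\psi'$ is a multiple of $z^{-2}$. Thus $\psi$ is bounded and strictly increasing. By construction, the drift of $\psi(z)$ is bounded above by a negative constant as long as $z\le R+1$.

Suppose that $k<\tau$ and $z(k)\le R$. By optional stopping, $z$ explodes or reaches $R+1$ in finite time, and it reaches $R+1$ first with conditional probability at most $\psi(R)/\psi(R+1)$. Therefore
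\begin{equation}\label{pos}
\PP(\tau<\infty\mid\cF_k)\ge1-\frac{\psi(R)}{\psi(R+1)}>0\qquad\text{on }\{k<\tau,\ z(k)\le R\}.
\end{equation}

On $[k,k+1]$, the function $\tilde c=\xi-w(t,Y)+w(k,Y)$ solves the differential equation in \eqref{ric} with $W$ replaced by $W-W(k)$. Since $\bar P\ge0$, we get $\tilde c'\le-\tilde c^2/4+C\zeta_k^2$, where
\[
\zeta_k=\sup_{k\le t\le k+1}\bigl(\|u(t)\|_{L^\infty}+\|W(t)-W(k)\|_{H^4}\bigr).
\]
Comparison with $4/(t-k)+C\zeta_k$ gives $z(k+1)\le C(1+\zeta_k)$ on $\{\tau=\infty\}$. The variables $\zeta_k$ are tight by stationarity, so $\liminf_k\zeta_k<\infty$ almost surely. Hence, almost surely on $\{\tau=\infty\}$, there is an integer $R$ for which \eqref{pos} applies at infinitely many integers $k$. But on this event $\PP(\tau<\infty\mid\cF_k)\to0$, by L\'evy's zero-one law. The event is therefore null.
\end{proof}

\subsection{Proof of Lemma~\ref{tight}}

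\emph{Proof of (i):}
Consider the stationary solution with marginal $\mu_\nu$. For fixed $\nu$, all terms below are integrable, because $\|u\|$ has all moments and $\E\|u_x\|^2<\infty$. In particular, the drifts have mean zero. Lemma~\ref{entropy} and \eqref{balance} give
\[
\E\Bigl[\|u\|^2\int y\Bigr]\le\frac{2\eta}{c_0}.
\]
Since $(q+|u|)_-\le y+\lambda$, we deduce from \eqref{BV} that
\begin{equation}\label{cubic}
\E\bigl[\|u\|^2\|q\|_{L^1}\bigr]\le C(1+\E\|u\|^2).
\end{equation}
Now take $S(q)=q\langle q\rangle^{p-2}$ in \eqref{itoS}. This function satisfies
\[
qS-\tfrac12q^2S'\ge\frac{3-p}2|q|^p,\qquad|S'|\le2(1+|q|),\qquad|S''|\le C .
\]
Using $|u^2-P|\le C\|u\|^2$ together with \eqref{balance} and \eqref{cubic}, we obtain
\[
\frac{3-p}2\,\E\int|q|^p\le C(1+\E\|u\|^2)\le C\Bigl(1+\E\int q^2\Bigr).
\]
None of the constants depends on $\nu$. Since $p>2$, the last term can be absorbed. Together with \eqref{cubic}, this proves (i).

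\emph{Proof of (ii):}
Let $(u^n,W^n)$ be stationary solutions with marginals $\mu_{\nu_n}$, and set
\[
R_n=\|u^n(0)\|+\esssup q^n(0).
\]
By stationarity, $R_n$ has the law of the same quantity at time $1$. Hence it is tight, by (i) and Lemma~\ref{visc}. The same two results show that the laws of
\[
\bigl(u^n,\ W^n,\ (q^n)^2\,dx\,dt,\ q^n(0)^2\,dx,\ R_n\bigr)
\]
are tight. Here the first component lies in $C([0,\infty)\times\T)$, the second in $C([0,\infty);H^4)$, and the next two in spaces of positive Radon measures with the vague topology. All these spaces are Polish. By Skorokhod's theorem, we may pass to a subsequence and assume almost sure convergence. Denote the limits of the first two components by $u$ and $W$.

By (i) and Fatou's lemma, $\liminf_n\|q^n(0)\|_{L^{5/2}}<\infty$ almost surely. Thus the limit of $q^n(0)^2dx$ has an integrable density, which we write as $q(0)^2+\sigma_0$. Since $\sup_nR_n<\infty$, Theorem~\ref{defect} applies almost surely on every $[0,T]$, with any integer $c_*\ge\sup_nR_n$. Let $\sigma$ be the resulting defect.

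The pair $(u,\sigma)$ is stationary. The independence of the future increments of $W^n$ from the past of $(u^n,W^n,(q^n)^2dx\,dt)$ also passes to the limit. Hence $W$ is a Wiener process for the filtration generated by $(u,W,\sigma)$. By Lemma~\ref{explode} and Fubini's theorem, almost surely $\tau(\alpha)<\infty$ for almost every $\alpha$ and every integer $c_*$. Now \eqref{def} and dominated convergence give
\[
\int_k^{k+1}\int\sqrt\sigma\,dx\,dt\to0\qquad\text{almost surely as }k\to\infty .
\]
The law of the left side does not depend on $k$. Therefore $\sigma=0$ almost surely, and $u$ is a dissipative solution.

In particular, $\int_0^1\|u^n\|^2dt\to\int_0^1\|u\|^2dt$ almost surely. These variables are uniformly integrable by (i). Stationarity then yields
\[
\E\|u^n(0)\|^2\to\E\|u(0)\|^2 .
\]
In the Hilbert space $L^2(\Omega;H^1)$, the sequence $u^n(0)$ converges weakly to $u(0)$, and its norms converge to the norm of the limit. It therefore converges strongly.
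\qed

\section{The rate of dissipation by wave breaking}\label{sec6}

We first derive the tail law by computing the flux of energy toward $q=-\infty$.

\begin{proof}[Proof of Theorem~\ref{T.tail}]
Let $u$ be the stationary dissipative solution from Lemma~\ref{tight}(ii). By Lemma~\ref{tight}(i) and Fatou's lemma,
\begin{equation}\label{lim3}
\E\bigl[\|u\|^2(1+\|q\|_{L^1})\bigr]<\infty .
\end{equation}
Let $S\in C^2$, with $S''$ bounded and $S'$ bounded on $(-\infty,0]$. We claim that \eqref{itoS}, with $\nu=0$, is the drift of $\int S(q)$. To see this, mollify the equation for $q$ in space, reading $uq_x$ as $(uq)_x-q^2$. Since $u\in L^\infty_tH^1$ and $q\in L^\infty_tL^2$, the commutator $u\,\partial_xq_\e-(uq_x)_\e$ tends to zero in $L^1_{t,x}$, by \cite[Lemma~II.1]{DL}. Along each path, $q$ is bounded above on bounded time intervals, so $S'(q_\e)$ is bounded uniformly in $\e$. We may thus pass to the limit in It\^o's formula for $\int S(q_\e)$.

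For $K>0$, let $S_K(q)=q^2-(q+K)_-^2$. Then $S_K'=2\max(q,-K)$ and
\[
qS_K-\tfrac12q^2S_K'=-K|q|(q+K)_- .
\]
Apply the claim to smooth averages of $S_K$ over $K$, and take expectations, which is allowed by \eqref{lim3}. With $\Phi(K)=\E\int|q|(q+K)_-$, we find that for almost every $K$,
\[
K\Phi(K)=\E\int\Bigl(2(u^2-P)\max(q,-K)+\Gamma_1\mathbf 1_{\{q>-K\}}\Bigr).
\]
As $K\to\infty$, the right side tends to $-2\E\int Pq+\int\Gamma_1$, by \eqref{lim3} and the identity $\int u^2q=0$. It\^o's formula for $\int u^2$ gives $2\E\int Pq+\int\Gamma_0=0$. Since $\Phi$ is continuous, we conclude that
\[
\lim_{K\to\infty}K\Phi(K)=2\eta .
\]
Now $\Phi(K)=\int_K^\infty m(s)\,ds$, where $m(s)=\E\int_{\{q<-s\}}|q|$ is nonincreasing. Comparing $m(K)$ with the difference quotients of $\Phi$ between $K$ and $(1\pm\e)K$ gives $K^2m(K)\to2\eta$. Finally,
\[
\E\,|\{q<-K\}|=\frac{m(K)}K-\int_K^\infty\frac{m(s)}{s^2}\,ds=\Bigl(2\eta-\frac{2\eta}3+o(1)\Bigr)K^{-3},
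\]
which is \eqref{tail}.
\end{proof}

In the absence of noise, the estimates of Section~\ref{sec5} give a rate of decay that depends neither on the viscosity nor on the data.

\begin{Theorem}
Let $W=0$ and $\kappa=0$. There is $C=C(L)$ such that $\|u(t)\|\le C/t$ for all $t>0$. This holds for every solution of \eqref{CHnu} with $\nu>0$ and $u(0)\in H_0$, and for every dissipative solution of \eqref{CH} with $u(0)\in\cX$.
\end{Theorem}

\begin{proof}
Let $\nu>0$ and $\|u(0)\|\le1$. Then $\|u\|$ is nonincreasing and $2\nu\int_0^\infty\|u_x\|^2dt\le1$. Integrating the bound of Lemma~\ref{entropy}, letting $\lambda\to0$, and using \eqref{BV}, we get
\[
\int_0^\infty\|u\|^2\|q\|_{L^1}\,dt\le C .
\]
Let $S$ be the odd function with $S'(q)=|q|\langle q\rangle^{-1/2}$. Since $S'(q)/|q|$ is strictly decreasing in $|q|$, the function $\Theta=qS-q^2S'/2$ is positive for $q\ne0$. It is asymptotic to $|q|^{5/2}/6$ at infinity, so $q^2\le\e+C_\e\Theta(q)$ for every $\e>0$. Also, $S'$ is Lipschitz and $|S'|\le|q|$. Thus \eqref{itoS}, applied to mollifications of $S$, gives $\int_0^\infty\int\Theta(q)\,dx\,dt\le C$. It follows that
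\[
T\|u(T)\|^2\le C\e T+C_\e .
\]
Hence there is $T_0=T_0(L)$ such that $\|u(T_0)\|\le1/2$, whatever the value of $\nu$.

For $a>0$, the function $au(at,x)$ solves the same equation with viscosity $a\nu$. For every $k\in\mathbb Z$, the norm therefore falls from $2^k$ to $2^{k-1}$ in time at most $2^{-k}T_0$. Summing over $k$ proves the bound for viscous solutions. It passes to dissipative solutions by Theorem~\ref{wp} and lower semicontinuity.
\end{proof}

\begin{thebibliography}{EKMS}

\bibitem[B]{B} J.M. Ball, \emph{Global attractors for damped semilinear wave equations}, Discrete Contin. Dyn. Syst. \textbf{10} (2004), 31--52.

\bibitem[Bo]{Bo} A. Boritchev, \emph{Sharp estimates for turbulence in white-forced generalised Burgers equation}, Geom. Funct. Anal. \textbf{23} (2013), 1730--1771.

\bibitem[Br]{Br} L. Brandolese, \emph{Local-in-space criteria for blowup in shallow water and dispersive rod equations}, Comm. Math. Phys. \textbf{330} (2014), 401--414.

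\bibitem[BrC]{BrC} L. Brandolese and M.F. Cortez, \emph{On permanent and breaking waves in hyperelastic rods and rings}, J. Funct. Anal. \textbf{266} (2014), 6954--6987.

\bibitem[BC]{BC} A. Bressan and A. Constantin, \emph{Global dissipative solutions of the Camassa--Holm equation}, Anal. Appl. \textbf{5} (2007), 1--27.

\bibitem[CH]{CH} R. Camassa and D.D. Holm, \emph{An integrable shallow water equation with peaked solitons}, Phys. Rev. Lett. \textbf{71} (1993), 1661--1664.

\bibitem[CGG]{CGG} Y. Chen, H. Gao, and B. Guo, \emph{Well-posedness for stochastic Camassa--Holm equation}, J. Differential Equations \textbf{253} (2012), 2353--2379.

\bibitem[CE]{CE} A. Constantin and J. Escher, \emph{Wave breaking for nonlinear nonlocal shallow water equations}, Acta Math. \textbf{181} (1998), 229--243.

\bibitem[CI]{CI} A. Constantin and R.I. Ivanov, \emph{On an integrable two-component Camassa--Holm shallow water system}, Phys. Lett. A \textbf{372} (2008), 7129--7132.

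\bibitem[CrH]{CrH} D. Crisan and D.D. Holm, \emph{Wave breaking for the stochastic Camassa--Holm equation}, Phys. D \textbf{376--377} (2018), 138--143.

\bibitem[D]{D} C.M. Dafermos, \emph{Generalized characteristics and the Hunter--Saxton equation}, J. Hyperbolic Differ. Equ. \textbf{8} (2011), 159--168.

\bibitem[DV]{DV} A. Debussche and J. Vovelle, \emph{Invariant measure of scalar first-order conservation laws with stochastic forcing}, Probab. Theory Related Fields \textbf{163} (2015), 575--611.

\bibitem[DL]{DL} R.J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem[EKMS]{EKMS} W. E, K. Khanin, A. Mazel, and Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. (2) \textbf{151} (2000), 877--960.

\bibitem[EKZ]{EKZ} I. Ekren, I. Kukavica, and M. Ziane, \emph{Existence of invariant measures for the stochastic damped Schr\"odinger equation}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{5} (2017), 343--367.

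\bibitem[GHKP]{GHKP} L. Galimberti, H. Holden, K.H. Karlsen, and P.H.C. Pang, \emph{Global existence of dissipative solutions to the Camassa--Holm equation with transport noise}, J. Differential Equations \textbf{387} (2024), 1--103.

\bibitem[HR]{HR} H. Holden and X. Raynaud, \emph{Dissipative solutions for the Camassa--Holm equation}, Discrete Contin. Dyn. Syst. \textbf{24} (2009), 1047--1112.

\bibitem[J]{J} G. Jamr\'oz, \emph{On uniqueness of dissipative solutions of the Camassa--Holm equation}, preprint (2016), arXiv:1611.00333.

\bibitem[XZ]{XZ} Z. Xin and P. Zhang, \emph{On the weak solutions to a shallow water equation}, Comm. Pure Appl. Math. \textbf{53} (2000), 1411--1433.

\end{thebibliography}
\end{document}
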